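\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}

\begin{document}

\title[Vanishing Brauer classes and discriminant 18]
{Vanishing Brauer Classes of Any Order and Cubic Fourfolds of Discriminant 18}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A cubic fourfold of discriminant $2r^2$ defines a $K3$ surface of degree two with a Brauer class of order dividing $r$. For every $r$, and for specializations of any rank, we determine the Picard lattice of this surface, the group of vanishing Brauer classes, and the position of the given class with respect to that group. The case of $r=2$ and rank three is a theorem of Galluzzi and van Geemen. For $r=3$ we use vanishing classes to pass from cubic fourfolds to $K3$ surfaces of degree $18$. As a result, every smooth cubic fourfold of discriminant $18$ with an associated $K3$ surface is rational.
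\end{abstract}

\maketitle

\section*{Introduction}
We work over the complex numbers. When the Picard rank of a $K3$ surface jumps in a family, some Brauer classes of the general fiber become trivial. Galluzzi and van Geemen \cite{GvG1} studied these vanishing classes for order two and a jump from rank one to rank two. Their main theorem \cite[Thm.~4.3.1]{GvG1} concerns the double plane of a cubic fourfold with a plane, that is, of a member of the Hassett divisor $\cC_8$. For each specialization in which the lattice $N^2$ of codimension two cycles acquires rank three, it gives the Picard lattice of the double plane and compares the vanishing class with the Clifford class.

We extend this theorem to all ranks and to all the divisors $\cC_{2r^2}$, $r\geq2$. The cubics in these divisors have twisted $K3$ surfaces by work of Huybrechts \cite{Hu}; see also \cite{MSTV}. Theorem \ref{main} expresses the Picard lattice and the vanishing classes directly in terms of intersection numbers on the cubic. The five cases of \cite{GvG1} are instances of one formula.

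Our main application is to rationality. A $K3$ surface $\Sigma$ is \emph{associated} to a cubic fourfold $X$ if the transcendental lattices $T(X)$ and $T(\Sigma)(-1)$ are Hodge isometric, where $(-1)$ reverses the sign of the form. The conjecture arising from the work of Hassett and Kuznetsov says that $X$ is rational exactly when such a $\Sigma$ exists. A recent preprint of Gu\'er\'e \cite{Gu} shows that the condition is necessary. According to the preprint \cite{OAI}, it is not sufficient in $\cC_d$ for large admissible $d$. It is therefore of interest to know on which Hassett divisors it is sufficient.

For $\cC_8$ sufficiency was proved by Singh \cite{Si}. He uses the theorem of \cite{GvG1} to replace the quadric surface bundle of the cubic by another one with the same Brauer class, coming from a $K3$ surface of degree eight or from a Verra fourfold (see \cite{GvG2}, \cite{JMM} for the latter).

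For $\cC_{18}$, Addington, Hassett, Tschinkel and V\'arilly-Alvarado \cite{AHTV} showed that the general member is fibered in sextic del Pezzo surfaces. They deduced rationality for those cubics, in a Zariski open subset, whose fibration has a rational section. Awada \cite{Aw} obtained finitely many further families by intersecting $\cC_{18}$ with divisors of rational cubics. In Theorem \ref{rational} we prove sufficiency on the whole divisor:
\begin{quote}
\emph{Every smooth cubic fourfold in $\cC_{18}$ which has an associated $K3$ surface is rational.}
\end{quote}
This includes infinitely many divisors in $\cC_{18}$ on which the fibrations have no section (\S\ref{examples}). Together with \cite{Gu}, it gives the conjecture for all of $\cC_{18}$.

The idea of changing a Brauer class by a vanishing class comes from \cite[Prop.~5.1.4]{GvG1} and \cite{Si}. To carry it out in order three, we attach to a double plane $S$ and a class $\alpha\in\Br(S)_3$ a birational class of fourfolds $Y(S,\alpha)$, and we show that it is compatible with specialization (Section \ref{sec:dp}). The $B$-fields of order three are of three types. For one type, $Y(S,\alpha)$ is the class of a cubic fourfold. For another type we prove that it is rational, using the lines on the adjoint variety of $G_2$ (Section \ref{sec:types}). Finally, if the cubic has an associated $K3$ surface and its Brauer classes are non-trivial, Theorem \ref{main} provides a vanishing class which turns the first type into the second.

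\section{Brauer groups and vanishing classes}

\subsection{$B$-fields}
For a $K3$ surface $S$, the $r$-torsion of the Brauer group is
$$
\Br(S)_r\,=\,H^2(S,\ZZ)/\big(\Pic(S)+rH^2(S,\ZZ)\big)\,=\,\mathrm{Hom}(T(S),\ZZ/r\ZZ)~.
$$
We write $[b]$ for the class of $b\in H^2(S,\ZZ)$; it has $B$-field $b/r$. The kernel of $\alpha\in\Br(S)_r$ on $T(S)$ is denoted by $T_\alpha(S)$.

\begin{definition}
Let $S$, with $\Pic(S)=\ZZ h$, specialize to a quasi-polarized $K3$ surface $S_0$ of Picard rank $\rho$, and identify their second cohomology groups. The \emph{vanishing group} is
$V=\ker\big(\Br(S)_r\to\Br(S_0)_r\big)$.
\end{definition}

Since $\Pic(S_0)$ is a primitive sublattice,
\begin{equation}\label{eq:V}
V\,=\,\big(\Pic(S_0)/\ZZ h\big)\otimes\ZZ/r\ZZ\,\cong\,(\ZZ/r\ZZ)^{\rho-1}~.
\end{equation}

\subsection{Classes of order three}\label{types}
Let $h^2=2$. Then
$$
h^\perp\,=\,\ZZ w\oplus\Lambda',\qquad w^2=-2,\qquad \Lambda'=U^{\oplus2}\oplus E_8(-1)^{\oplus2}~,
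$$
and $H^2(S,\FF_3)=\FF_3h\oplus(h^\perp\otimes\FF_3)$. A \emph{lift} of $\alpha\in\Br(S)_3$ is a non-zero $\beta\in h^\perp\otimes\FF_3$ with $[\beta]=\alpha$. Its \emph{type} is $\beta^2\in\FF_3$ (cf.\ \cite{MSTV}). If the Picard rank is at least two, a class may have lifts of different types.

By a \emph{double plane} we mean a double cover of $\PP^2$ branched along a smooth sextic. A quasi-polarized $(S,h)$ of degree two is a double plane if and only if $\Pic(S)\cap h^\perp$ has no class of square $-2$. Let $\mathcal M_j$ be the moduli space of double planes with a pair $\pm\beta$ of type $j$. It is finite over the moduli space of double planes.

\begin{lemma}\label{irr}
The space $\mathcal M_1$ is irreducible. If $(S,h)$ is quasi-polarized of degree two and $\beta$ has type $1$, then $\ker(\beta:h^\perp\to\FF_3)$ is Hodge isometric to the primitive cohomology of a quasi-polarized $K3$ surface $S_\beta$ of degree $18$, and $T(S_\beta)\cong T_{[\beta]}(S)$.
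\end{lemma}

\begin{proof}
A class $\beta$ of type $1$ is the reduction of a vector of square $-2$ and divisibility one in $h^\perp$. Indeed, if $\beta=\pm w$, take $\pm w+3e$ with $e\in\Lambda'$ primitive isotropic. Otherwise lift $\beta$ to $jw+y$ with $y\in\Lambda'$ primitive, write $y=e+af$ for a hyperbolic pair $e,f$, and replace $a$ by $j^2-1$, which is congruent to it modulo $3$.

By Eichler's criterion \cite[Prop.~3.3]{GHS}, all these vectors are equivalent under isometries which preserve the components of the period domain. This proves irreducibility, and allows us to assume $\beta=w$. The kernel is then $\langle-18\rangle\oplus\Lambda'$, and $S_\beta$ exists by the surjectivity of the period map.
\end{proof}

We fix a countable algebraically closed subfield of $\CC$ over which our moduli spaces and the maps between them are defined. A point is \emph{very general} if it is generic over this field. Two very general points of an irreducible space are conjugate under $\mathrm{Aut}(\CC)$. So it suffices to prove a birational equivalence at one of them.

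\section{Cubic fourfolds of discriminant $2r^2$ and their specializations}

\subsection{Lattices}
Let $X$ be a smooth cubic fourfold with hyperplane class $h_3$. The lattice $H^4(X,\ZZ)$ is unimodular of signature $(21,2)$. We put $\deg x=x\cdot h_3^2$. As $(h_3^2)^\perp$ is even, we have $x^2\equiv\deg x \bmod 2$. Let $N^2(X)$ be the lattice of integral $(2,2)$-classes and $T(X)=N^2(X)^\perp$. The divisor $\cC_d$ consists of the $X$ for which $N^2(X)$ has a primitive rank two sublattice $K_d\ni h_3^2$ of discriminant $d$. The values $d=2,6$ do not occur \cite{Ha}.

Let $d=2r^2$, $r\geq2$. If $K_d=\langle h_3^2,G\rangle$, then $3G^2-(\deg G)^2=2r^2$, so $\deg G\equiv\pm r\bmod3$. Hence $K_d$ has a basis $h_3^2,F$ with
$$
\deg F=r,\qquad F^2=r^2~.
$$
We call such an $F$ a \emph{marking}. For $r=2$ it is the class $h_3^2-P$ of the quadric residual to the plane $P$. For $r=3$ the lattice $K_{18}$ has two markings, $F$ and $F'=2h_3^2-F$.

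\subsection{The twisted $K3$ surface of a marking}
On the group
$$
L_F=\{x\in H^4(X,\ZZ):\ x\cdot F\equiv0\bmod r\}
$$
we define two linear forms and a bilinear form:
\begin{equation}\label{eq:form}
\begin{gathered}
s(x)=\frac{x\cdot F}{r},\qquad t(x)=\deg x-s(x),\\
\langle x,y\rangle=s(x)s(y)+t(x)t(y)-x\cdot y~.
\end{gathered}
\end{equation}

\begin{proposition}\label{lattice}
The form \eqref{eq:form} makes $\Lambda_F=L_F/\ZZ F$ an even unimodular lattice of signature $(3,19)$. The image $h$ of $h_3^2$ satisfies $\langle h,x\rangle=t(x)$ and $\langle h,h\rangle=2$. There is a $b\in\Lambda_F$, unique modulo $r$, with $\langle b,x\rangle\equiv s(x)\bmod r$ for all $x$, and
$$
\langle b,h\rangle\equiv1\bmod r,\qquad \langle b,b\rangle\equiv2\bmod 2r~.
$$
The kernel of $b:h^\perp\to\ZZ/r\ZZ$ is $K_d^\perp(-1)$, and it has index $r$.
\end{proposition}

\begin{proof}
In the unimodular lattice $H^4(X,\ZZ)(-1)\oplus\langle1\rangle^{\oplus2}$ the vector $(h_3^2,1,1)$ is characteristic and has square $-1$. Its orthogonal complement
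$$
\widetilde H=\{(x,s,t):\ \deg x=s+t\}
$$
is therefore even and unimodular, of signature $(4,20)$. (It is a model of the Mukai lattice of \cite{AT}.) It contains
$$
e=(F,r,0),\qquad\lambda=(h_3^2,1,2),\qquad\mu=(h_3^2,2,1)~.
$$
The products of $\lambda$ and $\mu$ with $(x,s,t)\in\widetilde H$ are $t$ and $s$ respectively. The vector $e$ is primitive and isotropic, and $x\mapsto\tilde x=(x,s(x),t(x))$ identifies $L_F$ with $e^\perp$. Thus $\Lambda_F=e^\perp/\ZZ e$, and $h$ is the image of $\lambda$.

Choose an isotropic $f\in\widetilde H$ with $e\cdot f=1$. Then $\mu-rf\in e^\perp$, and its image $b$ satisfies the stated congruences. Finally $K_d^\perp=\{s=t=0\}$, and $s(F)=r$, $t(F)=0$. This gives the kernel, and its index follows by comparing the discriminants $2r^2$ and $2$.
\end{proof}

The period of $X$ lies in $K_d^\perp\otimes\CC$. So $(\Lambda_F,h)$ is the second cohomology of a quasi-polarized $K3$ surface $S_F$ of degree two. We put $\alpha_F=[b]\in\Br(S_F)_r$.

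\subsection{The specializations}
We can now describe all specializations at once.

\begin{theorem}\label{main}
Let $(X,F)$ be a marked cubic fourfold with $N^2(X)=K_{2r^2}$, and let $(S,\alpha)=(S_F,\alpha_F)$. Let $X_M$ be a smooth specialization of $X$ with $N^2(X_M)=M$, of any rank, and let $S_M$ be its $K3$ surface. Put $M_0=M\cap L_F$.
\begin{enumerate}
\item The Picard lattice of $S_M$ is $M_0/\ZZ F$ with the form \eqref{eq:form}.
\item The map $x\mapsto[x]$ identifies $(M_0/K_{2r^2})\otimes\ZZ/r\ZZ$ with the vanishing group $V\subset\Br(S)_r$. The invariants of $[x]$ and its product with $\alpha=[b]$ are given by
$$
\langle h,x\rangle=t(x),\qquad\langle x,x\rangle=s(x)^2+t(x)^2-x^2,\qquad\langle b,x\rangle\equiv s(x)\bmod r~.
$$
\item For $x\in M$ one has $[rx]=(x\cdot F)\,\alpha$, and these are all the multiples of $\alpha$ in $V$. Thus the order of $\alpha$ on $S_M$ is $\gcd\{x\cdot F:x\in M\}$.
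\item There is a Hodge isometry $T(X_M)\cong T_\alpha(S_M)(-1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $y\in K_d^\perp\otimes\CC$ we have $\langle x,y\rangle=-x\cdot y$. Taking for $y$ the period of $X_M$ gives (1). Then (2) follows from \eqref{eq:V} and Proposition \ref{lattice}. By the same proposition, $T_\alpha(S_M)$ consists of the $y\in K_d^\perp$ which are orthogonal to $M_0$. This is (4).

Let $x\in M$ and $y\in h^\perp$. Then $t(y)=0$, so $\langle rx,y\rangle\equiv(x\cdot F)s(y)\bmod r$. This is the formula in (3). Conversely, suppose $j\alpha=[x]$ with $x\in M_0$. Then $x-jb\in\ZZ h+r\Lambda_F$. In $\widetilde H$ this gives
$$
\tilde x-j\mu-i\lambda-ae=rz
$$
for some integers $i,a$ and some $z=(z_0,s_0,t_0)\in\widetilde H$. As $M$ is primitive, $z_0\in M$. Taking the product with $e$ gives $-j=z\cdot e=rs_0-z_0\cdot F$, so $j\equiv z_0\cdot F\bmod r$. The statement on the order follows because $h_3^2\cdot F=r$.
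\end{proof}

\subsection{The case $r=2$}
The discriminant group of $K_8^\perp$ is cyclic, so this lattice has only one even overlattice of index two. By \cite{Vo} and \cite[Prop.~3.2.1]{GvG1}, $S$ is then the double plane of the quadric bundle of $X$, and $\alpha$ is the Clifford class.

Let $C$ be the branch curve. Recall from \cite[\S\S2.2, 2.3]{GvG1} that $\Br(S)_2=\FF_2\alpha\oplus J(C)_2$. A class $[y]$ lies in $J(C)_2$ if $\langle h,y\rangle$ is even. Otherwise it is a theta characteristic with the parity of $\langle y,y\rangle/2$. The stabilizer of $\alpha$ in the monodromy group is the orthogonal group of the quadratic form $q$ on $J(C)_2$ for which $q(p)=1$ means that $\alpha+p$ is even.

Since $\deg P=1$, we can write $M=K_8\oplus W$ as a group, with $W$ orthogonal to $h_3^2$. Put $\tau(m)=m\cdot P$ and $W_0=\{m\in W:\tau(m)\text{ is even}\}$.

\begin{corollary}\label{r2}
One has $\Pic(S_M)=\ZZ h\oplus W_0$, with
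$$
\langle h,m\rangle=\tfrac12\tau(m),\qquad\langle m,m'\rangle=\tfrac12\tau(m)\tau(m')-m\cdot m'~.
$$
Give $W_0/2W$ the quadratic form $m^2/2\bmod2$. There is an isometric embedding $p:W_0/2W\to(J(C)_2,q)$ such that $[m]=\frac12\tau(m)\alpha+p(m)$ for $m\in W_0$.
\begin{enumerate}
\item If $W_0=W$, then $\alpha\notin V$. The orbit of $V$ under the stabilizer of $\alpha$ is determined by the quadratic space $W/2W$ and its linear form $\tau/2$.
\item If $W_0\neq W$, then $V=\FF_2\alpha\oplus\mathrm{im}(p)$. Its orbit is determined by the quadratic space $W_0/2W$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $m\in W_0$ we have $t(m)=-s(m)=\tau(m)/2=:j$, which gives the Picard lattice. The vector $y=m+j(b+h)$ is orthogonal to $h$ and $b$ modulo $2$, and $\langle y,y\rangle/2\equiv m^2/2\bmod 2$. So $p(m):=[y]$ lies in $J(C)_2$ and $q(p(m))=m^2/2$. By Theorem \ref{main}(2),(3), the kernel of $p$ on $W_0$ is $2W$. The statements on orbits follow from Witt's extension theorem.
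\end{proof}

For $W=\ZZ m$, with $\tau(m)=\tau$ and $m^2=2n$, the Picard lattice is
$$
\begin{pmatrix}2&\tau/2\\ \tau/2&\tau^2/2-2n\end{pmatrix}\quad(\tau\text{ even}),\qquad
\begin{pmatrix}2&\tau\\ \tau&2\tau^2-8n\end{pmatrix}\quad(\tau\text{ odd})~,
$$
and Corollary \ref{r2} reduces to \cite[Thm.~4.3.1]{GvG1}.

\section{Fibrations in sextic del Pezzo surfaces}\label{sec:dp}

\subsection{Surfaces over a field}
Let $Y$ be a smooth del Pezzo surface of degree six over a field $k$ of characteristic zero. We use the following facts from \cite[\S3]{AHTV}. The two contractions of $Y_{\bar k}$ to $\PP^2$ define a quadratic \'etale algebra $K$ and a birational morphism from $Y_K$ to a Severi--Brauer surface $\Pi$ over $K$. The conjugation of $K/k$ sends $[\Pi]\in\Br(K)_3$ to $-[\Pi]$. If $Y$ has a zero-cycle of degree prime to six, then it is $k$-rational.

The two contractions embed $Y$ in the Weil restriction $R=R_{K/k}\Pi$. Over $\bar k$, this exhibits $Y$ as an intersection of two divisors of type $(1,1)$ in $\PP^2\times\PP^2$.

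The next lemma belongs to the birational classification of these surfaces, for which see Kurz and Yasinsky \cite{KY}. We give a direct proof.

\begin{lemma}\label{dp6}
Let $Y,Y'$ be sextic del Pezzo surfaces over $k$, each with a zero-cycle of degree three. Assume that they define the same quadratic field $K$ and the same subgroup of $\Br(K)$. Then they are birational over $k$. If the subgroup is trivial, they are rational.
\end{lemma}

\begin{proof}
If the subgroup is trivial, both surfaces have $K$-points, hence zero-cycles of degree one, and they are rational. Assume that it is non-trivial. After a conjugation of $K$, both surfaces define the same $\Pi$ and lie in the same $R$.

The three pairs of opposite vertices of the hexagon of lines on $Y$ define a cubic algebra $L$ and a zero-cycle of degree two on $Y_L$. As $Y(k)=\emptyset$, the algebra $L$ is a field. The surface $Y_L$ is rational. Hence $\Pi$ splits over $KL$, and $Y'_L$ is rational too. The Weil restrictions of $Y_L$ and $Y_L'$ to $k$ are then rational. So there are closed points $Z\in Y$ and $Z'\in Y'$, with residue field $L$, whose blow-ups are smooth cubic surfaces.

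Their images in $\Pi$ are non-collinear triples, which correspond to two embeddings of $KL$ in the division algebra of $\Pi$. By the Skolem--Noether theorem, an automorphism of $\Pi$ carries one to the other. Since $R(L)=\Pi(KL)$, we may assume $Z=Z'$.

Over $\bar k$, choose coordinates $x_i,y_i$ in which $Z$ consists of the points $z_i=(e_i,e_i)$. The $(1,1)$-forms which vanish on $Z$ and are singular at $z_1$ are spanned by $x_2y_3$ and $x_3y_2$, and similarly for $z_2,z_3$. These three pencils are permuted by the Galois group. Therefore
$$
\Big(\frac{x_2y_3}{x_3y_2},\ \frac{x_3y_1}{x_1y_3},\ \frac{x_1y_2}{x_2y_1}\Big)
$$
descends to a rational map from $R$ to a $k$-form $Y_Z$ of the surface $u_1u_2u_3=1$. This map depends only on $(R,Z)$.

No member of these pencils contains $Y$, because a $(1,1)$-divisor containing $Y$ is smooth along $Y$. So on the cubic surface $\mathrm{Bl}_ZY$ the $i$-th pencil cuts out the pencil of conics residual to the $i$-th exceptional line. Conics from two different pencils have intersection number one. Thus $Y\dashrightarrow Y_Z$ is birational, and the same holds for $Y'$.
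\end{proof}

\begin{definition}
Let $S$ be a double plane and $\alpha\in\Br(S)_3$. We denote by $Y(S,\alpha)$ any fourfold over $\PP^2$ whose generic fiber is a sextic del Pezzo surface with a zero-cycle of degree three, with $K=\CC(S)$ and with $[\Pi]=\pm\alpha$.
\end{definition}

By Lemma \ref{dp6}, $Y(S,\alpha)$ is unique up to birational equivalence and $Y(S,0)$ is rational. Its existence is part of the next proposition.

\subsection{Specialization}
We will use the theorem of Kontsevich and Tschinkel \cite[Thm.~1]{KT} in this form: if two smooth projective families over a smooth connected curve have birational very general fibers, then their fibers over every point are birational. To apply it we need smooth families of the fourfolds $Y(S,\alpha)$.

\begin{proposition}\label{family}
Let $\pi:\mathcal S\to\PP^2\times\Delta$ be a family of double planes over a smooth curve, let $0\in\Delta$ and let $\beta\in H^2(S_0,\FF_3)$. After replacing $\Delta$ by an \'etale neighborhood of $0$, the class $\beta$ extends to a locally constant family $\beta_t$, and there is a smooth projective family $\mathcal Y\to\Delta$ whose fiber over each $t$ is a $Y(S_t,[\beta_t])$.
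\end{proposition}

\begin{proof}
\emph{Step 1: a $\PP^2$-bundle on $\mathcal S$.} We identify $\FF_3$ with $\mu_3$. We claim that $\beta$ is the class of a $\PP^2$-bundle $\PP(\cE_0)$, where $\cE_0$ is a simple, locally free, twisted sheaf on $S_0$.

If $[\beta]=0$, take a stable bundle of rank three with the appropriate determinant \cite[Thm.~5.2.5]{HL}. If $[\beta]\neq0$, then it has index three \cite{dJ}, so there is a reflexive, hence locally free, twisted sheaf of rank three. Its class in $H^2(S_0,\mu_3)$ differs from $\beta$ by a divisor class. An elementary transformation along a suitable smooth very ample curve removes this difference. The result is simple, since its endomorphisms form a finite dimensional $\CC$-subalgebra of a division algebra.

By Serre duality, the traceless endomorphisms of $\cE_0$ have no $H^2$. So the $\PP^2$-bundle extends to all infinitesimal neighborhoods of $S_0$. By Grothendieck existence and Artin approximation, it extends to a $\PP^2$-bundle $\mathcal P$ on $\mathcal S$ after an \'etale base change. We take $\Delta$ affine and put $B=\PP^2\times\Delta$.

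\emph{Step 2: a universal family of surfaces.} Let $\iota$ be the covering involution. \'Etale locally on $B$ we have $\mathcal P=\PP(\cE)$. The $\iota$-invariant part of $\pi_*(\cE^\vee\otimes\iota^*\cE^\vee)$ is locally free of rank nine, and the projectivizations of these sheaves glue. As $\Br(B)=0$, the result is the projectivization of a vector bundle $\cN$, which we may take to be globally generated. Outside the branch divisor, the fibers of $\cN$ are the spaces of $(1,1)$-forms on the fibers $\PP^2\times\PP^2$ of the Weil restriction of $\mathcal P$.

Consider a general quadruple $(\phi_1,\phi_2,\psi_1,\psi_2)$ of such forms. There are coordinates, unique up to order and scaling, in which $\phi_1$ and $\phi_2$ are diagonal. Delete the diagonal terms of $\psi_1$ and $\psi_2$. The two resulting forms define a surface through the three points $(e_i,e_i)$. It is a smooth sextic del Pezzo surface, because any such surface with three general points on it has equations of this form.

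We obtain a family of surfaces, each with a subscheme of length three, over an open subset $E^\circ$ of the total space $E$ of $\cN^{\oplus4}$. Let $\cU$ be its closure in the ambient $\PP^8$-bundle over $E$. Let $\widetilde\cU\to\cU$ be a projective resolution which is functorial for smooth morphisms \cite[Thm.~3.36]{Ko}.

The branch divisor is smooth over $\Delta$. So, \'etale locally on $B$, the pair $(\mathcal S,\mathcal P)$ is a product with $\Delta$. The same then holds for $\cU$ and for $\widetilde\cU$. In particular $\widetilde\cU$ is smooth over $\Delta$.

\emph{Step 3: a general section.} Let $\Gamma$ be a finite dimensional space of sections generating $\cN^{\oplus4}$. The evaluation $B\times\Gamma\to E$ is smooth, so the pull-back $\mathcal W$ of $\widetilde\cU$ to $B\times\Gamma$ is smooth over $\Delta$. By generic smoothness, $\mathcal W_0\to\Gamma$ is smooth over a general $\sigma\in\Gamma$. Hence the projective morphism $\mathcal W\to\Delta\times\Gamma$ is smooth over a neighborhood of $(0,\sigma)$.

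After shrinking $\Delta$, the family $\sigma^*\widetilde\cU\to\Delta$ is smooth, and $\sigma(\PP^2\times\{t\})$ meets $E^\circ$ for all $t$. Let $\mathcal Y$ be its component which dominates $B$. The fibers $\mathcal Y_t$ are smooth and connected. The generic fiber of $\mathcal Y_t\to\PP^2$ is a sextic del Pezzo surface with a zero-cycle of degree three, and its Severi--Brauer surface is the generic fiber of $\mathcal P_t$.
\end{proof}

\section{The fourfolds $Y(S,\alpha)$ for types $0$ and $1$}\label{sec:types}

\subsection{Type $0$: cubic fourfolds}
Let $r=3$. By Proposition \ref{lattice}, the class $\beta_0=b+h$ is a lift of $\alpha_F$, and
\begin{equation}\label{eq:b0}
\langle\beta_0,\beta_0\rangle\equiv0,\qquad\langle\beta_0,x\rangle\equiv\deg x\pmod3\qquad(x\in L_F)~.
\end{equation}

\begin{proposition}\label{cubic}
Let $X\in\cC_{18}$ and let $F$ be a marking for which $S_F$ is a double plane. Then $X$ is birational to $Y(S_F,\alpha_F)$.
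\end{proposition}

\begin{proof}
Let first $X$ be very general. By \cite[Thms.~2, 6 and \S\S5, 6]{AHTV}, the blow-up $X'$ of $X$ along an elliptic ruled surface is a flat family of sextic del Pezzo surfaces over $\PP^2$, with at worst du Val singularities. It has a trisection, and its field $K$ is the function field of a double plane $S$, on which $[\Pi]$ is a class $\alpha\in\Br(S)_3$. Thus $X'$ is a $Y(S,\alpha)$.

By Kuznetsov's decomposition for such families \cite{Ku21}, there is a fully faithful Fourier--Mukai functor $D^b(S,\pm\alpha)\to D^b(X')$. We pass to topological $K$-theory as in \cite{HS} and \cite[\S2]{AT}. The functor induces a map from the twisted Mukai lattice of $S$ to $K_{\rm top}(X')$ which preserves the Euler forms and the period lines. Its adjoint induces a left inverse. So it identifies the smallest primitive sublattices whose complexifications contain the periods. On $S$ this sublattice is $T_\alpha(S)$. On $X'$ it lies in the direct summand $K_{\rm top}(X)$, and it is $T(X)(-1)$ by \cite[Prop.~2.3]{AT}. Therefore
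$$
T_\alpha(S)\cong T(X)(-1)=K_{18}^\perp(-1)~.
$$
It follows that $T(S)$ is an even overlattice of index three of $K_{18}^\perp(-1)$. The discriminant group of $K_{18}\cong\langle3\rangle\oplus\langle6\rangle$ has exactly two isotropic subgroups of order three, generated by $F/3$ and by $F'/3$. They correspond to the overlattices $h^\perp\subset\Lambda_F$ and $h^\perp\subset\Lambda_{F'}$, since the projection of $x\in L_F$ with $t(x)=0$ to $K_{18}\otimes\QQ$ is $s(x)F/3$. By the Torelli theorem, $(S,\pm\alpha)$ is the twisted surface of one of the two markings.

The moduli space of marked cubics of discriminant $18$ is irreducible \cite[Prop.~5.2.1]{Ha}. On the open subset where $S_F$ is a double plane, the map $(X,F)\mapsto(S_F,\pm\beta_0)\in\mathcal M_0$ is algebraic by Borel's theorem. So the proposition holds for every very general marked cubic.

Now take any $(X,F)$ in this open subset, and join it to a very general point by an irreducible curve. After a finite base change and shrinking, the normalization of this curve carries a family of smooth cubics and the corresponding family of double planes with their classes $\beta_0$. Proposition \ref{family} and \cite{KT} give the result.
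\end{proof}

\subsection{Type $1$: $K3$ surfaces of degree $18$}
Let $\mathfrak g$ be the Lie algebra of $G_2$, and let $\Omega\subset\PP(\mathfrak g)=\PP^{13}$ be the adjoint variety, with hyperplane class $D$. We use the following known facts.
\begin{enumerate}
\item[(a)] The lines on $\Omega$ are parametrized by a smooth quadric $Q\subset\PP^6$, with hyperplane class $A$. Both projections $p:I\to Q$ and $q:I\to\Omega$ of the incidence variety are $\PP^1$-bundles. The rank two bundle $\cE=p_*q^*\cO(D)$, a twist of the Cayley bundle, is generated by $H^0(\cE)=\mathfrak g^\vee$, and $c_1(\cE)=3A$, $c_2(\cE)=3A^2$. A general section vanishes on a flag threefold $\PP(T_{\PP^2})$. See \cite{Ot} and \cite[\S2.5]{Fu}.
\item[(b)] For a general three dimensional $N\subset\mathfrak g^\vee$, the linear section $\Sigma_N=\Omega\cap\PP(N^\perp)$ is a $K3$ surface of degree $18$, and the general $K3$ surface of degree $18$ arises in this way \cite{Mu88}.
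\item[(c)] The dual variety $\Omega^\vee$ is a sextic hypersurface, and $C_N=\PP(N)\cap\Omega^\vee$ is smooth for general $N$. For very general $N$, the double plane $S_N$ branched along $C_N$ is the moduli space of sheaves on $\Sigma_N$ with Mukai vector $(3,D,3)$ (\cite{KR}; see also \cite{Ku06}). So there is a Hodge isometric embedding $T(\Sigma_N)\subset T(S_N)$ by \cite{Mu87}.
\end{enumerate}
Consider
$$
Z_N=\{(v,[\xi])\in Q\times\PP(N):\ \xi(v)=0\ \text{in }\cE_v\}~.
$$
Let $\mathcal G$ be a dense open subset of the Grassmannian of such $N$ on which $\Sigma_N$, $C_N$ and $Z_N$ are smooth of the expected dimension, and $\Sigma_N$ contains no line.

\begin{lemma}\label{g2}
There are locally constant classes $\beta_N\in h^\perp\otimes\FF_3$ on the surfaces $S_N$, $N\in\mathcal G$, such that:
\begin{enumerate}
\item $Y(S_N,[\beta_N])$ is rational;
\item $[\beta_N]=0$ if and only if $\Sigma_N$ has a divisor of degree prime to three.
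\end{enumerate}
\end{lemma}

\begin{proof}
The projection $\epsilon:Z_N\to Q$ is an isomorphism over the set of lines which are disjoint from $\Sigma_N$. Each other line meets $\Sigma_N$ in one point. On $q^{-1}(\Sigma_N)$, evaluation gives an exact sequence
\begin{equation}\label{eq:K}
0\to\mathcal K\to N\otimes\cO\to\mathcal L\to0,\qquad\mathcal L=\ker\big(p^*\cE\to q^*\cO(D)\big)~.
\end{equation}
The $\PP^1$-bundle $J=\PP(\mathcal K)$ is an irreducible fourfold which maps bijectively onto the exceptional locus of $\epsilon$. Hence $Z_N$ is irreducible and has Picard rank two. The generic fiber of $Z_N\to\PP(N)$ then has Picard rank one.

A section $\xi$ of $\cE$ is transverse to the zero section if and only if the divisor it defines in $I$ is smooth. That divisor is $q^{-1}(\Omega\cap\{\xi=0\})$, so the condition is $[\xi]\notin\Omega^\vee$. Thus $Z_N$ is smooth over $\PP(N)-C_N$. Its fibers there are del Pezzo threefolds of degree six and Picard rank two, that is, flag threefolds.

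The two contractions of these threefolds give an \'etale double cover of $\PP(N)-C_N$, with a $\PP^2$-bundle on it. The cover is connected, because the generic fiber has Picard rank one. So it is the complement of the ramification curve in $S_N$. Let $\alpha_N$ be the Brauer class of the $\PP^2$-bundle. The two planes are dual to each other, so $\iota^*\alpha_N=-\alpha_N$. As $\iota$ is the identity on the ramification curve, the residue of $\alpha_N$ there equals its own negative. It is also killed by three, so it vanishes, and $\alpha_N\in\Br(S_N)_3$.

The same argument gives a three-torsion Brauer class on the total space of the family of the $S_N$ over $\mathcal G$. Lift it to a class with coefficients in $\mu_3$, restrict to the fibers and project to $h^\perp\otimes\FF_3$. This defines $\beta_N$, with $[\beta_N]=\alpha_N$.

(1) Let $Q'\subset Q$ be a general hyperplane section and let $Y=\epsilon^{-1}(Q')$. It is birational to $Q'$, hence rational. The generic fiber of $Y\to\PP(N)$ is a smooth hyperplane section of a flag threefold. So it is a sextic del Pezzo surface with $K=\CC(S_N)$ and $[\Pi]=\pm\alpha_N$. A plane in $Q'$ gives a zero-cycle of degree three on it, since $c_2(\cE)=3A^2$. Thus $Y$ is a $Y(S_N,\alpha_N)$.

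(2) The class $\alpha_N$ is trivial if and only if the generic fiber of $Z_N\to\PP(N)$ has a zero-cycle of degree prime to three. Equivalently, $H^2\cdot\Gamma\not\equiv0\bmod3$ for some $2$-cycle $\Gamma$ on $Z_N$, where $H$ is the hyperplane class of $\PP(N)$. The group $CH_2(Z_N)$ is generated by $\epsilon^*CH_2(Q)$ and the image of $CH_2(J)$. On the first subgroup the degree is divisible by three, as $\epsilon_*H^2=3A^2$.

Put $\ell=c_1(\mathcal L)=3A-D$. By \eqref{eq:K}, on $J$ we have
$$
H^2=\ell\,(H-\ell)\equiv-D\,(H-\ell)\pmod3~.
$$
So for $\Gamma\in CH_2(J)$ we get $H^2\cdot\Gamma\equiv-D\cdot\gamma$, where $\gamma\in\Pic(\Sigma_N)$ is the push-forward of $(H-\ell)\cdot\Gamma$. Every $\gamma$ occurs: lift it to a $1$-cycle on $q^{-1}(\Sigma_N)$ and take for $\Gamma$ its inverse image in $J$. This proves (2).
\end{proof}

We now identify $\beta_N$ by means of one specialization in which it vanishes.

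\begin{proposition}\label{type1}
Let $S$ be a double plane. If $\alpha\in\Br(S)_3$ has a lift of type $1$, then $Y(S,\alpha)$ is rational.
\end{proposition}

\begin{proof}
By (b), there is a ball in $\mathcal G$ on which the period map of the $\Sigma_N$ is open. Trivialize the cohomology over it. There are countably many isometric embeddings of $D^\perp\subset H^2(\Sigma_N,\ZZ)$ into $h^\perp\subset H^2(S_N,\ZZ)$, and each preserves the periods over a closed analytic subset. By (c), one of them does so over the whole ball. It has index three. We can write
$$
\begin{gathered}
H^2(\Sigma_N,\ZZ)=\langle e,f\rangle\oplus\Lambda',\qquad D=e+9f,\\
h^\perp=\ZZ w\oplus\Lambda',\qquad 3w=e-9f~,
\end{gathered}
$$
with $e,f$ a hyperbolic pair, because $D^\perp$ has only one even overlattice of index three.

The vectors $\kappa=jw+3y$, with $j\equiv1\bmod3$ and $y\in\Lambda'$, have dense directions in $h^\perp\otimes\mathbb R$. So there are such a $\kappa$ and an $N$ in the ball for which $\Pic(S_N)\otimes\QQ$ is spanned by $h$ and $\kappa$. On $\Sigma_N$ the class
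$$
\tfrac19(jD-3\kappa)=2jf-y
$$
is then algebraic, of degree $2j$. By Lemma \ref{g2}(2), $\beta_N$ lies in the vanishing group of this specialization, which is spanned by $\kappa\equiv w$. The same lemma, applied at a point where $\Pic(\Sigma_N)=\ZZ D$, shows that $\beta_N\neq0$. Therefore $\beta_N=\pm w$, which has type $1$.

The pairs $(S_N,\pm\beta_N)$ thus fill a Euclidean open subset of $\mathcal M_1$. By Lemmas \ref{irr} and \ref{g2}(1), the proposition holds at every very general point of $\mathcal M_1$. For an arbitrary $S$, join its branch curve to a very general sextic by a pencil. Then apply Proposition \ref{family}, and compare $\mathcal Y$ with $\PP^4\times\Delta$ using \cite{KT}.
\end{proof}

\section{Associated $K3$ surfaces and rationality in $\cC_{18}$}

\subsection{The rationality theorem}
A smooth cubic fourfold has an associated $K3$ surface if and only if it lies in a $\cC_d$ with $d$ \emph{admissible}, that is, not divisible by $4$, by $9$ or by an odd prime congruent to $2$ modulo $3$ (\cite{Ha}, \cite[Thm.~3.1 and \S8]{AT}).

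\begin{theorem}\label{rational}
Let $X\in\cC_{18}$ be a smooth cubic fourfold, with markings $F$ and $F'=2h_3^2-F$. Then $X$ has an associated $K3$ surface if and only if one of the following holds.
\begin{enumerate}
\item One of $F,F'$ has intersection number prime to three with a class in $N^2(X)$. In this case $S_F$, respectively $S_{F'}$, is associated to $X$.
\item Condition {\rm(1)} fails, and there is an $x\in N^2(X)$ with $\deg x=0$ and $x^2\equiv2\bmod3$. In this case $\alpha_F$ has a lift $\beta$ of type $1$, and the $K3$ surface $S_\beta$ of degree $18$ is associated to $X$.
\end{enumerate}
In both cases $X$ is rational.
\end{theorem}

\begin{proof}
By Theorem \ref{main}(3), condition (1) says that $\alpha_F=0$ or $\alpha_{F'}=0$. The corresponding surface is then associated to $X$ by Theorem \ref{main}(4).

Assume that (1) fails. Then $N^2(X)\subset L_F$. Since $F+F'=2h_3^2$, every class in $N^2(X)$ has degree divisible by three. So each $K_d\subset N^2(X)$ has a basis $h_3^2,x$ with $\deg x=0$, and $d=3x^2$. If $d$ is admissible, then $x^2/2$ is a product of primes congruent to $1$ modulo $3$. Hence $x^2\equiv2\bmod3$, and (2) holds.

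Conversely, let $x$ be as in (2) and put $t=t(x)=-s(x)$. By Theorem \ref{main} and \eqref{eq:b0}, the class $\kappa=x+th\in\Pic(S_F)$ satisfies
$$
\langle h,\kappa\rangle=3t\equiv0,\qquad\langle\kappa,\kappa\rangle=6t^2-x^2\equiv1,\qquad\langle\beta_0,\kappa\rangle\equiv0\pmod3~.
$$
Adding this vanishing class to $\beta_0$ gives a lift $\beta=\beta_0+\kappa$ of $\alpha_F$ of type $1$. By Lemma \ref{irr} and Theorem \ref{main}(4), $S_\beta$ is associated to $X$.

It remains to prove rationality. Suppose first that $S_F$ and $S_{F'}$ are both double planes. By Proposition \ref{cubic}, $X$ is birational to $Y(S_F,\alpha_F)$ and to $Y(S_{F'},\alpha_{F'})$. In case (1), one of these is rational by Lemma \ref{dp6}. In case (2), the first is rational by Proposition \ref{type1}.

Suppose now that one of the two surfaces, say $S_F$, is not a double plane. By Theorem \ref{main}(1) there is a $y\in N^2(X)\cap L_F$ with $t(y)=0$ and $\langle y,y\rangle=-2$. Changing $y$ by a sign and a multiple of $F$, we may assume that $s=s(y)$ is $0$ or $1$. Then
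$$
\deg y=s,\qquad y\cdot F=3s,\qquad y^2=s^2+2~.
$$
If $s=0$, then $\langle h_3^2,y\rangle$ has discriminant $6$, which is impossible. So $s=1$, and $F-y$ has degree $2$ and square $6$. Together with $h_3^2$ it spans a lattice of discriminant $14$. Thus $X\in\cC_{14}$, and every smooth cubic in $\cC_{14}$ is rational \cite{BRS}.
\end{proof}

\subsection{Divisors on which the fibrations have no section}\label{examples}
Let $\sigma\in\{0,1\}$ and let $n\geq10$, $n\equiv1\bmod3$. Consider the lattice $M$ with basis $h_3^2,F,m$ and Gram matrix
$$
\begin{pmatrix}3&3&0\\3&9&3\sigma\\0&3\sigma&2n\end{pmatrix},\qquad\text{so that}\qquad
M\cong\langle3\rangle\oplus\begin{pmatrix}6&3\sigma\\3\sigma&2n\end{pmatrix}~.
$$
The second summand embeds primitively in $U^{\oplus2}\subset(h_3^2)^\perp$, so $M$ embeds primitively in $H^4(X,\ZZ)$. Apart from $K_{18}$, every $K_d\subset M$ has $d\geq6n\geq60$. The image of the period map is the complement of the divisors of discriminant $2$ and $6$ \cite{La}, \cite{Lo}. So $M$ defines a non-empty divisor in $\cC_{18}$.

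For a very general $X$ in this divisor, Theorem \ref{main} gives
$$
\Pic(S_F)\cong\begin{pmatrix}2&\sigma\\ \sigma&2\sigma^2-2n\end{pmatrix}~,
$$
and both $\alpha_F$ and $\alpha_{F'}$ have order three. The criterion of \cite{AHTV} therefore does not apply. Moreover $X$ lies in no other $\cC_d$ with $d<60$; in particular it lies in none of $\cC_8$, $\cC_{14}$, $\cC_{24}$, $\cC_{26}$, $\cC_{38}$, $\cC_{42}$. By Theorem \ref{rational}, all cubics in these infinitely many divisors are rational.

\subsection{Remark}
By the main result of the preprint \cite{Gu}, which is not used above, a rational smooth cubic fourfold has an associated $K3$ surface. With that result, conditions (1) and (2) of Theorem \ref{rational} describe exactly the rational members of $\cC_{18}$. Theorem \ref{main} holds for every $r$, but our rationality argument depends on the del Pezzo fibration, and we make no claim about rationality for $r\geq4$.

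\end{document}
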